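\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ep}{\epsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{A uniform Kazhdan constant for the automorphism groups of free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a two-generated group with Kazhdan's property $(T)$ which maps onto $\Aut(F_n)$ for all large $n$. It follows that there is an $\ep>0$ such that every $\Aut(F_n)$, $n\geq4$, has a generating pair with Kazhdan constant at least $\ep$. The construction applies to Nielsen moves over any group equipped with finitely many constants, endomorphisms and bihomomorphisms. In particular, for large $n$, the elementary automorphisms of $\Z[x_1,\dots,x_n]$ of degree at most two generate a Kazhdan group, with a constant independent of $n$.
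\end{abstract}

\section{Introduction}

We say that a group $\Gamma$ has \emph{Kazhdan constant} $(k,\ep)$ if it is generated by a set $S$ of at most $k$ elements with the following property. In a unitary representation of $\Gamma$ without non-zero invariant vectors, every unit vector is moved a distance at least $\ep$ by some element of $S$. Property $(T)$ means that this holds for some $k$ and some $\ep>0$.

For the elementary generators of $SL_n(\Z)$, the best $\ep$ has order $n^{-1/2}$ \cite{Sh1,Ka1}. Hadad \cite{H}, building on Kassabov \cite{Ka2}, found other generators for which $k$ and $\ep$ do not depend on $n$. Ershov and Jaikin-Zapirain \cite{EJ} later proved that $EL_3(R)$ has property $(T)$ for every finitely generated ring $R$. This gives a structural reason for such uniformity: the single Kazhdan group $EL_3(\Z\langle x,y\rangle)$ maps onto every $SL_{3n}(\Z)$. Common Kazhdan covers of this kind are studied in \cite{EJK} under the name of mother groups.

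The non-commutative counterpart of $GL_n(\Z)$ is the automorphism group $\Aut(F_n)$ of the free group. It has property $(T)$ for $n\geq4$, by work of Kaluba, Kielak, Nowak, Ozawa and Nitsche \cite{KNO,KKN,N1}. The known estimates \cite{KKN} concern the $4n(n-1)$ Nielsen generators, for which $\ep$ must tend to zero. To our knowledge no uniform constant was known, for any $k$. We obtain one with the smallest possible $k$.

\begin{thm}\label{uniform}
There is an $\ep>0$ such that $\Aut(F_n)$ has Kazhdan constant $(2,\ep)$ for every $n\geq4$.
\end{thm}

As in the linear case, there is a common cover behind this.

\begin{thm}\label{cover}
There is a two-generated group with property $(T)$ which maps onto $\Aut(F_n)$ for all sufficiently large $n$. There is a finitely presented, and even a hyperbolic, group with property $(T)$ which maps onto $\Aut(F_n)$ for every $n\geq4$.
\end{thm}

The range $n\geq4$ is optimal, since $\Aut(F_2)$ and $\Aut(F_3)$ do not have property $(T)$ (see \cite{Mc} for the latter). The generators have to be chosen with care: for each fixed $n$, the infimum of $\ep$ over all finite generating sets is zero \cite{LY}.

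Both theorems come from a more general result. An \emph{operation} on a group $A$ is a map $a:A^r\to A$, with $r\in\{0,1,2\}$, which is a homomorphism in each variable separately. For $r=0$ this is just an element of $A$. Given a finite list of operations, let $E_n(A)$ be the group of permutations of $A^n$ generated by the \emph{moves}
\[
z_i\mapsto z_i\,a(z_{j_1},\dots,z_{j_r})\qquad\text{and}\qquad z_i\mapsto a(z_{j_1},\dots,z_{j_r})\,z_i .
\]
Here $i,j_1,\dots,j_r$ are distinct, the other coordinates are unchanged, and $a$ is either the identity map or an operation from the list.

\begin{thm}\label{general}
For every $l$ there are an integer $n_0$ and a two-generated group $\Gamma_l$ with property $(T)$ such that $\Gamma_l$ maps onto $E_n(A)$ for every group $A$ with $l$ operations and every $n\geq n_0$. In particular, all these groups $E_n(A)$ have a common Kazhdan constant $(2,\ep(l))$.
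\end{thm}

The group $A$ need not be abelian or finitely generated. If $A$ is the additive group of a ring $R$, and the operations are left multiplications by generators of $R$, then $E_n(A)=EL_n(R)$. If $A=F_n$ and the list is empty, then $E_n(A)$ is the subgroup $S\Aut(F_n)$ of index two in $\Aut(F_n)$. Binary operations give polynomial automorphisms.

\begin{cor}\label{poly}
Let $R$ be a commutative ring generated by $l$ elements. Let $Q_n(R)$ be the group of automorphisms of $R[x_1,\dots,x_n]$ generated by the maps $x_i\mapsto x_i+f$, where $f$ has degree at most two and does not involve $x_i$. There are $n_0$ and $\ep>0$, depending only on $l$, such that $Q_n(R)$ has Kazhdan constant $(2,\ep)$ for all $n\geq n_0$.
\end{cor}

The group $Q_n(R)$ contains the elementary automorphisms of all degrees in $n-1$ variables. Caprace and Kassabov \cite{CK} proved property $(T)$ for related groups, from rank three on, over $\mathbb F_p$ with $p$ large in terms of the degrees, and over $\Z[1/30]$. Corollary \ref{poly} needs large rank, but it inverts no primes and is uniform in the rank.

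Following Lubotzky and Pak \cite{LP}, we also get product replacement graphs of bounded degree.

\begin{cor}\label{pr}
Let $n\geq4$ and let $K$ be a finite group. The pair of generators in Theorem \ref{uniform} defines a $4$-regular Schreier graph on $K^n=\mathrm{Hom}(F_n,K)$. Its connected components are expanders, with a constant independent of $n$ and $K$.
\end{cor}

\begin{rem}\rm
The proof uses compactness and gives no numerical value of $\ep$ or $n_0$. The computer-assisted results of \cite{KNO,KKN,N1} are used only for finitely many $n$.
\end{rem}

The first idea of the proof is taken from \cite{Ka2,H}. We cut the coordinates into a fixed number of blocks and let each move act on whole blocks. It then suffices to prove property $(T)$ for one universal group of block moves. In the linear case this is a group over a matrix ring. For free groups it is not, and we use instead the limiting method of Nitsche \cite{N2}. That method rests on sorting the terms of the squared Laplacian by the overlap of their indices, as in \cite{KKN}. Sauer and Schesler \cite{SS} recently turned it into a general criterion, using weak limits of generators. Lemmas \ref{limit}--\ref{weak} below follow \cite{N2,SS}.

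The criterion of \cite{SS} does not apply to block moves. Two right moves with the same target and different operations have a commutator which still changes that target, and this violates their local commutator condition. We avoid such pairs altogether by multiplying the Laplacian of the \emph{right} moves by the Laplacian of the \emph{left} moves. The remaining non-commuting pairs are handled by a positivity lemma (Lemma \ref{positive}). It does not require the weak limits to be projections, and so it also covers constants and binary operations.

\section{Background}

\subsection{Property $(T)$ and cocycles}

We use the following facts from \cite{BHV}. Every finite generating set of a Kazhdan group has a positive Kazhdan constant, and this constant does not decrease in quotients. Property $(T)$ passes to finite direct products and to overgroups of finite index. Every discrete Kazhdan group is a quotient of a finitely presented Kazhdan group \cite{Sh2}, and the latter is a quotient of a hyperbolic Kazhdan group \cite[Corollary 1.2]{BO}.

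We regard all Hilbert spaces as real ones, and write $[g,h]=ghg^{-1}h^{-1}$. A \emph{cocycle} for an orthogonal representation is a map $b$ with $b(gh)=b(g)+g\,b(h)$. Put
\[
v(g)=b(g)+b(g^{-1})=(1-g^{-1})b(g),\qquad \omega(g,h)=\ip{v(g)}{v(h)} .
\]

\begin{lem}\label{cocycle}
(a) If $g$ and $h$ commute, then $(g-1)b(h)=(h-1)b(g)$ and $\omega(g,h)=\|(g-1)b(h)\|^2$.

(b) If a perfect subgroup $P$ fixes a vector $u$, then $b(g)\perp u$ for all $g\in P$.
\end{lem}

\begin{proof}
The first identity is $b(gh)=b(hg)$. Since $g$ and $h$ commute, $\omega(g,h)=\ip{(1-h)b(g)}{(1-g)b(h)}$, which gives the second. In (b), the map $g\mapsto\ip{b(g)}{u}$ is a homomorphism $P\to\mathbb R$.
\end{proof}

\subsection{The universal group of moves}

To reach every $n$ we need blocks of two sizes, so we work with two \emph{sorts} $\tau=1,2$. Fix a finite set of \emph{labels}. Each label has a target sort and an ordered list of at most two source sorts. For each $\tau$ there is a distinguished label $\mathrm{id}_\tau$, with target sort $\tau$ and a single source, of sort $\tau$.

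A \emph{structure} consists of two groups $A_1,A_2$ and, for each label, a map between the prescribed sorts which is a homomorphism in each variable. The label $\mathrm{id}_\tau$ must be the identity of $A_\tau$.

Let $I$ be a set of \emph{sites}, with countably infinitely many of each sort. In a given structure, consider the tuples $(z_i)_{i\in I}$ with $z_i\in A_\tau$ when $i$ has sort $\tau$. Take a label $a$, a site $i$ and a tuple of sites $J$, all distinct and of the sorts prescribed by $a$. Define the right and left moves
\[
R^a_{i,J}:\ z_i\mapsto z_i\,a(z_J),\qquad\qquad L^a_{i,J}:\ z_i\mapsto a(z_J)\,z_i .
\]
The site $i$ is the \emph{target}, the sites of $J$ are the \emph{sources}, and together they form the \emph{support}. We write $R_{ij}$ and $L_{ij}$ for moves with an identity label. Maps are composed from right to left.

Let $G$ be the free group on the symbols $R^a_{i,J},L^a_{i,J}$, modulo all words which act trivially in every structure. Thus an identity between moves holds in $G$ if it holds on tuples. An element is \emph{supported in} $S\subset I$ if it is a word in moves with supports in $S$. For $m=(m_1,m_2)$, let $I(m)$ consist of the first $m_\tau$ sites of each sort $\tau$, and let $G(m)$ be the subgroup of elements supported in $I(m)$. It is finitely generated and acts on $A_1^{m_1}\times A_2^{m_2}$ in every structure.

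Let $W$ be generated by the finitary sort-preserving permutations of the sites and the sign changes $\varepsilon_i:z_i\mapsto z_i^{-1}$. Conjugation by $\varepsilon_i$ interchanges $R^a_{i,J}$ and $(L^a_{i,J})^{-1}$, inverts the moves with $i$ among their sources, and fixes the other moves. Hence $W$ acts on $G$ by automorphisms, written $g\mapsto w(g)$. The finite subgroup $W(m)$ of elements supported in $I(m)$ preserves $G(m)$.

\subsection{Relations}

The following are checked directly on tuples.

\medskip\noindent\textbf{(R1)} Suppose that neither of two moves has its target among the sources of the other. They commute if their targets differ, or if one is a right move and the other a left move. They also commute if they have the same binary label, because the values of a bihomomorphism commute. (Expand $a(zz',yy')$ in both orders.)

\medskip\noindent\textbf{(R2)} Let $x=R^a_{i,J}$ and $y=R^{a'}_{k,J'}$ have supports meeting exactly in $i$, where $i\in J'$. Then
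\[
y\,x^{\pm1}=\kappa^{\pm1}x^{\pm1}y ,
\]
where $\kappa=[y,x]$ multiplies $z_k$ on the right by the value of $a'(z_{J'})$ with $a(z_J)$ substituted for $z_i$. The map $\kappa$ does not involve $z_i$. It is therefore unchanged if $i$ is replaced, in both $x$ and $y$, by a new site of the same sort. The same holds for two left moves. In particular,
\begin{equation}\label{comm}
[R_{ki},R^a_{i,J}]=R^a_{k,J},\qquad [L_{ki},L^a_{i,J}]=L^a_{k,J}.
\end{equation}

\noindent\textbf{(R3)} For sites $i\neq k$ of the same sort, the element
\[
s_{ik}=R_{ki}L_{ik}^{-1}L_{ki}=L_{ki}R_{ik}^{-1}R_{ki}
\]
is the \emph{signed swap} $(z_i,z_k)\mapsto(z_k^{-1},z_i)$.

\medskip
By (\ref{comm}), the following groups are perfect: $G$ itself, the subgroup generated by the moves supported outside a given finite set, and the subgroup generated by the moves whose target is not a given site.

\section{Proof of Theorem \ref{general}}

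The main step is the following.

\begin{prop}\label{main}
For every set of labels there is an $m_0$ such that $G(m)$ has property $(T)$ whenever $m_0\leq m_1\leq m_2\leq 2m_1$.
\end{prop}

Suppose not. Then there is a sequence of pairs $m$ with $m_1\to\infty$ and $m_1\leq m_2\leq2m_1$ for which $G(m)$ is not Kazhdan. We will construct a non-zero cocycle on $G$ and then show that it vanishes.

\subsection{A limiting cocycle}

Consider the pairs $(x,y)$ in which $x$ is a right move and $y$ is a left move, up to permutations of the sites. Let $\mathcal D$ be a set of representatives of the pairs with disjoint supports. Let $\mathcal P$ be a set of representatives of the pairs whose supports share exactly one site. Both sets are finite.

\begin{lem}\label{limit}
There are an orthogonal representation of $G$ on a Hilbert space $\mathcal H$, a non-zero cocycle $b$ whose values span a dense subspace, and an orthogonal action of $W$ with $w\,b(g)=b(w(g))$ and $w(gu)=w(g)\,wu$, such that:

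(i) $\omega(x,y)=0$ for all moves $x,y$ with disjoint supports;

(ii) $\sum_{(x,y)\in\mathcal P}\theta_{x,y}\,\omega(x,y)\leq0$ for some numbers $\theta_{x,y}>0$.
\end{lem}

\begin{proof}
Fix $m$ in the sequence. For each label, average $2-x-x^{-1}$ over the right moves $x$ in $I(m)$ with that label, and let $\Delta^R$ be the sum of these averages. Define $\Delta^L$ likewise. The element $\Delta=\Delta^R+\Delta^L$ is $W(m)$-invariant.

Take a representation $\pi$ of $G(m)$ with almost invariant vectors and no non-zero invariant vector. Then $0$ lies in the spectrum of $\Delta$ but is not an eigenvalue. A non-zero vector $\xi$ in the spectral subspace of $(0,m_1^{-2}]$ satisfies
\[
0<\|\Delta\xi\|^2\leq m_1^{-2}\ip{\Delta\xi}{\xi}.
\]
Replace $\pi$ by $\bigoplus_{w\in W(m)}\pi\circ w$ and $\xi$ by the diagonal vector, and rescale so that $\ip{\Delta\xi}{\xi}=1$. The inequality persists, and $\psi_m(g)=\|g\xi-\xi\|^2$ is now $W(m)$-invariant. If $x_a$ denotes a right move with label $a$, then
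\begin{equation}\label{norm}
2\sum_a\psi_m(x_a)=1 .
\end{equation}
Let $\omega_m$ be the function $\omega$ for the cocycle $g\mapsto g\xi-\xi$. By (\ref{norm}), $|\omega_m|\leq4$ on pairs of moves. Also
\[
2\ip{\Delta^R\xi}{\Delta^L\xi}\leq\|\Delta\xi\|^2\leq m_1^{-2}.
\]

Choose a right move and a left move with given labels, independently and uniformly in $I(m)$. Their supports are disjoint with probability $1-O(m_1^{-1})$. A pattern from $\mathcal P$ with these labels, whose shared site has sort $\tau$, has probability $m_\tau^{-1}+O(m_1^{-2})$. All other overlaps together have probability $O(m_1^{-2})$. Therefore
\begin{equation}\label{count}
\sum_{\mathcal D}\bigl(1-O(m_1^{-1})\bigr)\,\omega_m(x,y)+\sum_{\mathcal P}\frac{\omega_m(x,y)}{m_{\tau(x,y)}}\leq O(m_1^{-2}).
\end{equation}
The terms of the first sum are non-negative by Lemma \ref{cocycle}(a). Hence they are $O(m_1^{-1})$, and the second sum is at most $O(m_1^{-2})$.

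By (\ref{norm}), $\psi_m(g)$ is at most the square of the length of any word in the moves of $I(m)$ representing $g$. Pass to a subsequence along which $\psi_m$ converges pointwise on the countable group $G$, and $m_1/m_2$ converges to a number in $[\frac12,1]$. The limit $\psi$ is $W$-invariant and conditionally of negative type, and it is non-zero by (\ref{norm}). The standard construction \cite[\S2.10]{BHV} gives $\mathcal H$ and $b$, with dense span, such that
\[
2\ip{b(g)}{b(h)}=\psi(g)+\psi(h)-\psi(g^{-1}h).
\]
This formula defines the action of $W$ and shows that $\omega_m\to\omega$. We obtain (ii) by multiplying the second sum in (\ref{count}) by $m_1$. We obtain (i) for the pairs in $\mathcal D$, and the other disjoint pairs follow by changing signs at the targets.
\end{proof}

\begin{lem}\label{local}
If $g$ and $h$ are supported in disjoint finite sets, then $g\,b(h)=b(h)$ and $b(g)\perp b(h)$. The space $\mathcal H$ has no non-zero $G$-invariant vector.
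\end{lem}

\begin{proof}
For moves, the first claim follows from Lemmas \ref{limit}(i) and \ref{cocycle}(a). It extends to words by the cocycle identity. So if $h$ is supported in $S$, then $b(h)$ is fixed by the perfect group of elements supported outside $S$. Lemma \ref{cocycle}(b) gives the second claim. Applied to $G$, it shows that an invariant vector is orthogonal to $b(G)$, hence zero.
\end{proof}

Let $t$ be a move or the inverse of one, and let $K\subset\supp t$. A \emph{$K$-sequence} for $t$ is a sequence $t_1,t_2,\dots$ of images of $t$ under permutations fixing $K$ pointwise, such that $\supp t_\mu\cap\supp t_\nu=K$ for $\mu\neq\nu$. If $K=\supp t$, the sequence is constant.

\begin{lem}\label{weak}
The operators $t_\nu$ converge weakly to a contraction, and the vectors $b(t_\nu)$ converge weakly to a vector $\beta_K(t)$. These limits do not depend on the $K$-sequence, and $\beta_K(t)$ is fixed by the elements of $W$ supported outside $K$. If $g$ is supported in a finite set $S$ with $S\cap\supp t\subset K$, then
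\begin{equation}\label{test}
\ip{b(t)}{b(g)}=\ip{\beta_K(t)}{b(g)} .
\end{equation}
\end{lem}

\begin{proof}
Let $g,h$ be supported in a finite set $S$. Any two copies of $t$ whose sites outside $K$ avoid $S$ differ by a permutation fixing $S\cup K$ pointwise. Such a permutation fixes $b(g)$ and $b(h)$. Thus $\ip{t_\nu b(g)}{b(h)}$ and $\ip{b(t_\nu)}{b(g)}$ are eventually constant, with values independent of the sequence. As $\|b(t_\nu)\|$ is constant and $b(G)$ spans a dense subspace, we get both convergence and (\ref{test}). An element of $W$ supported outside $K$ fixes $t_\nu$ for large $\nu$, so it fixes $\beta_K(t)$.
\end{proof}

We write $\beta_i$ for $\beta_{\{i\}}$.

\subsection{Positivity}

\begin{lem}\label{positive}
Let $x,y$ be moves whose supports meet exactly in a site $i$, which is the target of $x$ and a source of $y$. Then $\omega(x,y)\geq0$.
\end{lem}

\begin{proof}
The value of $\omega$ is unchanged by $W$ and by inverting either argument. After changing signs at the two targets, we may assume that $x$ and $y$ are right moves. Choose $\{i\}$-sequences $x_\mu$ and $y_\nu$ such that $\supp x_\mu\cap\supp y_\nu=\{i\}$ for all $\mu,\nu$. Let $X$ and $Y$ be the weak limits of these operators, and put
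\[
p_\pm=\beta_i(x^{\pm1}),\quad q_\pm=\beta_i(y^{\pm1}),\quad p=p_++p_-,\quad q=q_++q_- .
\]
Since $\omega(x_\mu,y_\nu)=\omega(x,y)$ for all $\mu,\nu$, we have $\omega(x,y)=\ip pq$.

Fix $g,h\in G$. As in Lemma \ref{weak}, the numbers $\ip{x_\mu y_\nu b(g)}{b(h)}$ and $\ip{b(x_\mu y_\nu)}{b(h)}$ do not depend on $\mu,\nu$ once both are large. Letting $\nu\to\infty$ and then $\mu\to\infty$, we see that they equal $\ip{XYb(g)}{b(h)}$ and $\ip{p_++Xq_+}{b(h)}$. The same reasoning applies to the products in the other order, and to inverses.

By (R2), $y_\nu x_\mu^{\pm1}=\kappa^{\pm1}x_\mu^{\pm1}y_\nu$. For large $\mu,\nu$, the element $\kappa$ is supported away from $h$, because we may replace $i$ by a new site in the word for $\kappa$. By Lemma \ref{local}, $\kappa^{\pm1}$ fixes $b(h)$ and $b(\kappa^{\pm1})\perp b(h)$. We conclude that $Y$ commutes with $X$ and $X^*$, and that
\begin{equation}\label{XY}
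(1-Y)p_+=(1-X)q_+,\qquad (1-Y)p_-=(1-X^*)q_+ .
\end{equation}
In the same way, since $y_\mu^{-1}$ and $y_\nu$ commute for $\mu\neq\nu$,
\begin{equation}\label{YY}
(1-Y)q_-=(1-Y^*)q_+ .
\end{equation}

The operators $P=2-X-X^*$ and $Q=2-Y-Y^*$ are positive. The operator $P$ commutes with $Y$, hence with $Y^*$ and $Q$. Also $Y$ commutes with $Y^*$, again because $y_\mu^{-1}$ and $y_\nu$ commute. By (\ref{XY}) and (\ref{YY}), we have $(1-Y)p=Pq_+$ and $Qq_+=(1-Y)q$. Hence
\[
(1-Y)Qp=QPq_+=PQq_+=(1-Y)Pq .
\]
So $Qp-Pq$ lies in $N=\ker(1-Y)$. As $Y$ is a contraction, $N=\ker Q$, and so $Qp\perp N$.

If $u\in N$, then $\ip{y_\nu u}{u}\to\|u\|^2$, so $y_\nu u\to u$ in norm. Therefore
\[
\ip qu=\lim_\nu\ip{b(y_\nu)}{u-y_\nu u}=0 .
\]
Thus $q\perp N$, and $Pq\perp N$ because $P$ preserves $N$. It follows that $Qp=Pq$. Finally, using $q\perp\ker Q$,
\[
\ip pq=\lim_{\delta\downarrow0}\ip{p}{Q(Q+\delta)^{-1}q}=\lim_{\delta\downarrow0}\ip{Pq}{(Q+\delta)^{-1}q}\geq0,
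\]
since $P$ and $(Q+\delta)^{-1}$ are commuting positive operators.
\end{proof}

Now consider a pair in $\mathcal P$. If the shared site is a target of one move and a source of the other, then $\omega\geq0$ by Lemma \ref{positive}. Otherwise the two moves commute by (R1), since one is a right move and the other a left move, and $\omega\geq0$ by Lemma \ref{cocycle}(a). By Lemma \ref{limit}(ii), $\omega$ vanishes on all of $\mathcal P$. Lemma \ref{cocycle}(a), together with sign changes at the targets, gives the following.

\medskip\noindent$(*)$ \emph{Let $x,y$ be moves whose supports share exactly one site. Then $x\,b(y)=b(y)$ if this site is a source of both, or if it is the target of both and the moves are on opposite sides.}

\subsection{The cocycle vanishes}

\begin{lem}\label{onesite}
If $t$ is a move or the inverse of one, and $i\in\supp t$, then $\beta_i(t)=0$. Consequently $b(t)\perp b(g)$ whenever $g$ is supported in a set which meets $\supp t$ in at most one site.
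\end{lem}

\begin{proof}
Suppose first that $i$ is a source of a move $y$, and put $u=\beta_i(y)$. By $(*)$ and Lemma \ref{local}, any move whose target is not $i$ fixes $b(y_\nu)$ for large $\nu$, so it fixes $u$. These moves generate a perfect group containing every $y_\nu$. By Lemma \ref{cocycle}(b), $\ip{b(y_\nu)}{u}=0$, and hence $u=0$. Applying $\varepsilon_i$ gives $\beta_i(y^{-1})=0$.

Now let $i$ be the target of a right move $x$, and put $u=\beta_i(x^{\pm1})$. Apply (\ref{XY}) with $y=R_{k'i}$, where $k'$ is a new site of the sort of $i$. We have just shown that $q_+=0$, so $Yu=u$ and $y_\nu u\to u$. The vector $u$ is fixed by all permutations and sign changes away from $i$. Hence $\|R_{ki}u-u\|$ does not depend on $k$, and so $R_{ki}u=u$ for all $k\neq i$ of the sort of $i$. Applying $\varepsilon_k$ gives $L_{ki}u=u$. By $(*)$ we also have $L_{ik}u=u$. By (R3), $u$ is fixed by every $s_{ik}$.

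By Lemma \ref{local}, $u$ is also fixed by all moves which do not involve $i$. Any other move is conjugate, by a suitable $s_{ik}$, to one of these or to its inverse. So $u$ is $G$-invariant, and $u=0$. Left moves follow by applying $\varepsilon_i$. The last claim follows from (\ref{test}).
\end{proof}

\begin{lem}\label{zero}
We have $b(t)=0$ for every move $t$.
\end{lem}

\begin{proof}
By $W$-invariance it is enough to treat right moves. If $t$ has no sources and has target $i$, then $b(t)=\beta_i(t)=0$.

\emph{One source.} Let $t=R^a_{i,j}$. Choose a new site $k$ of the sort of $i$, and put $t'=R^a_{k,j}$ and $e=R_{ik}$. The moves $t$ and $t'$ commute, and by $(*)$ each fixes the cocycle value of the other. The relation $et'=tt'e$ from (\ref{comm}) therefore gives
\begin{equation}\label{tri}
(e-1)b(t')=b(t)+(tt'-1)b(e).
\end{equation}
Take the inner product with $b(t')$. The right side becomes
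\[
\ip{b(t)}{b(t')}-\ip{b(e)}{v(t')},
\]
which is zero by Lemma \ref{onesite}. So $\ip{e\,b(t')}{b(t')}=\|b(t')\|^2$, and $e$ fixes $b(t')$. Now (\ref{tri}) reads $b(t)=(1-tt')b(e)$. Using Lemma \ref{onesite} again,
\[
\|b(t)\|^2=\ip{b(e)}{(1-t^{-1})b(t)}=\ip{b(e)}{v(t)}=0 .
\]

\emph{Two sources.} We prove by induction on $|K|$ that $\beta_K(t)=0$ for every binary move $t$ and every non-empty $K\subset\supp t$. Sign changes then give the same for inverses. The case $|K|=1$ is Lemma \ref{onesite}, and the case $|K|=3$ is what we want.

Let $|K|\geq2$, and choose a source $j\in K$. Choose a new site $k$ of the sort of $j$ and a $K$-sequence $t_\nu$ which avoids $k$. Put $u=\beta_K(t)$ and $x=R_{jk}$, and let $\kappa_\nu$ be $t_\nu$ with $j$ replaced by $k$. By (R2), $t_\nu x=\kappa_\nu x\,t_\nu$. We already know that $b(x)=0$, so
\begin{equation}\label{bin}
b(t_\nu)=b(\kappa_\nu)+\kappa_\nu x\,b(t_\nu).
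\end{equation}
For $\mu\neq\nu$, the supports of $\kappa_\nu$ and $t_\mu$ meet in $K\setminus\{j\}$. By induction and (\ref{test}),
\begin{equation}\label{orth}
b(\kappa_\nu^{\pm1})\perp b(t_\mu^{\pm1})\qquad\text{for all choices of signs.}
\end{equation}
These two moves commute by (R1), so $\kappa_\nu$ fixes $b(t_\mu)$ by Lemma \ref{cocycle}(a). Pairing (\ref{bin}) with $b(t_\mu)$ gives
\[
\ip{b(t_\nu)}{b(t_\mu)}=\ip{x\,b(t_\nu)}{b(t_\mu)}.
\]
Letting $\mu\to\infty$ and then $\nu\to\infty$, we get $\|u\|^2=\ip{xu}{u}$. Thus $R_{jk}$ fixes $u$.

The moves $R_{kj}$ and $L_{kj}$ commute with $t_\nu$, and $b$ vanishes on them. By Lemma \ref{cocycle}(a) they fix $b(t_\nu)$, and hence $u$. By (R3), $s=s_{jk}$ fixes $u$. Since $b(s)=0$, we have $s\,b(t_\nu)=b(st_\nu s^{-1})=b(\kappa_\nu^{\pm1})$. By (\ref{orth}),
\[
\|u\|^2=\ip{su}{u}=\lim_\nu\lim_\mu\ip{b(\kappa_\nu^{\pm1})}{b(t_\mu)}=0 .\qedhere
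\]
\end{proof}

Lemma \ref{zero} contradicts Lemma \ref{limit}. This proves Proposition \ref{main}.

\subsection{Two generators}

The next lemma uses the classical device of storing many generators in one element with sparse support; compare \cite{NN}.

\begin{lem}\label{two}
If $m_1$ and $m_2$ are distinct, sufficiently large primes, then $G(m)$ is generated by two elements.
\end{lem}

\begin{proof}
Identify the sites of sort $\tau$ with $\Z/m_\tau$. The signed swaps generate all signed permutations of determinant one of these sites, and in particular all even permutations. So $G(m)$ contains an element $\rho$ which adds $1$ to every site of both sorts.

Choose moves with pairwise disjoint supports as follows: two right and two left moves for each identity label, and one right move for each other label. Place them in the set $B=\{2,4,\dots,2^D\}$ in each sort, leaving one site of $B$ of sort $1$ unused. Here $D$ depends only on the labels. Let $\gamma$ be the product of these moves. If $m_1,m_2>2^{D+1}$, then the non-zero differences of elements of $B$ are distinct modulo each $m_\tau$, and $B$ is disjoint from $B+1$. We claim that $\Lambda=\langle\rho,\gamma\rangle$ is all of $G(m)$.

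Let $R_{ij}$ and $R_{kk'}$ be the two right factors of $\gamma$ with label $\mathrm{id}_\tau$. Choose $d$ congruent to $j-k$ modulo $m_\tau$ and to $1$ modulo the other prime. The supports of $\gamma$ and $\rho^d\gamma\rho^{-d}$ meet only in $j$. Hence
\[
[\gamma,\rho^d\gamma\rho^{-d}]=[R_{ij},R_{j,k'+d}]=R_{i,k'+d}.
\]
Conjugating by $\rho$, we find that $\Lambda$ contains $R_{p,p+\delta}$ for all $p\in\Z/m_\tau$ and some $\delta\neq0$. As $m_\tau$ is prime, (\ref{comm}) gives all $R_{pp'}$ of sort $\tau$. In the same way $\Lambda$ contains all $L_{pp'}$, and so it contains all signed swaps.

If $R^a_{i,J}$ is a factor of $\gamma$, and $k\notin B$ has the sort of $i$, then $[R_{ki},\gamma]=R^a_{k,J}$. Conjugation by products of signed swaps now gives every right and left move with label $a$, up to inversion.
\end{proof}

\subsection{Blocks}

We now prove Theorem \ref{general}. Adding trivial operations does not change $E_n(A)$, so we may assume that $A$ has $l$ operations of each arity. Use the following labels:
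\begin{itemize}
\item $\mathrm{id}_\tau$ and a second unary label $\sigma_\tau$, from sort $\tau$ to itself;
\item a unary label $\pi_{\tau'\tau}$ from sort $\tau$ to sort $\tau'$, for all $\tau,\tau'\in\{1,2\}$;
\item one label for each operation of $A$, with target and sources of sort $1$.
\end{itemize}
This set depends only on $l$. By Bertrand's postulate there are primes $m_1<m_2<2m_1$ which are large enough for Proposition \ref{main} and Lemma \ref{two}. Put $\Gamma_l=G(m)$ and $n_0=m_1m_2+1$.

Every $n\geq n_0$ can be written as $n=m_1N_1+m_2N_2$ with $N_1,N_2\geq1$. Put $A_\tau=A^{N_\tau}$, so that $A^n=A_1^{m_1}\times A_2^{m_2}$. We call the factors \emph{blocks}. Let $\sigma_\tau$ be the cyclic shift of the coordinates of $A_\tau$, and let
\[
\pi_{\tau'\tau}(z_1,\dots,z_{N_\tau})=(z_1,1,\dots,1)\in A_{\tau'} .
\]
Let each operation of $A$ act on $A_1$ by reading the first coordinates of its arguments and writing its value in the first coordinate, with $1$ elsewhere. This is a structure, so $\Gamma_l$ acts on $A^n$. Let $E$ be its image. Every block move is a product of moves of $A^n$, and so $E\subset E_n(A)$.

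For the converse, consider the homomorphisms $f:A_\tau\to A_{\tau'}$ such that $E$ contains the right and left moves defined by $f$ between any two distinct blocks of these sorts. By (R2), applied through a third block, these homomorphisms are closed under composition. They therefore include all $\sigma_{\tau'}^{\,p}\pi_{\tau'\tau}\sigma_\tau^{\,q}$. This gives the moves $z_i\mapsto z_iz_j$ and $z_i\mapsto z_jz_i$ for any two coordinates in different blocks. By (\ref{comm}) we also get them within a block.

Hence $E$ contains all signed swaps of coordinates of $A^n$. For each operation of $A$, it also contains a right and a left move on first coordinates of blocks. Conjugating these by products of signed swaps gives all moves with that operation, up to inversion. Thus $E=E_n(A)$. \qed

\section{Proofs of Theorems \ref{uniform} and \ref{cover} and the corollaries}

\begin{proof}[Proof of Theorem \ref{cover}]
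The group $\Aut(F_n)$ acts faithfully on $F_n^{\,n}=\mathrm{Hom}(F_n,F_n)$, by $\alpha\cdot f=f\circ\alpha^{-1}$. With $A=F_n$ and no operations, the moves are the Nielsen transformations or their inverses. These generate $S\Aut(F_n)$, so $E_n(A)=S\Aut(F_n)$. The block construction with $l=0$ gives a homomorphism
\[
G(m)\longrightarrow\prod_{n\geq n_0}\Aut(F_n).
\]
Its image $\Lambda_0$ has property $(T)$ and projects onto each $S\Aut(F_n)$.

For a block $p$, let $\iota_p$ be the element of the product which, for every $n$, inverts the first coordinate of block $p$. For $p\neq p'$, the product $\iota_p\iota_{p'}$ is the square of the signed swap of the two first coordinates. By (R3) it is a fixed word in moves with labels $\pi_{\tau'\tau}$, so it lies in $\Lambda_0$. Given a block move $t$, choose $p'\neq p$ outside its support. Then $\iota_{p'}$ commutes with $t$, so
\[
\iota_p\,t\,\iota_p^{-1}=(\iota_p\iota_{p'})\,t\,(\iota_p\iota_{p'})^{-1}\in\Lambda_0 .
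\]
Thus $\Lambda_0$ has index two in $\Gamma=\langle\Lambda_0,\iota_p\rangle$. The group $\Gamma$ has property $(T)$ and maps onto $\Aut(F_n)$ for every $n\geq n_0$.

Take for $p$ the unused site of $B$ in the proof of Lemma \ref{two}. The element $\iota_p$ involves only block $p$, and $\rho\,\iota_p\rho^{-1}=\iota_{p+1}$. So the commutators in that proof are unchanged when $\gamma$ is replaced by $\gamma\iota_p$. It follows that $\langle\rho,\gamma\iota_p\rangle$ contains $\Lambda_0$, and then also $\iota_p$. Hence $\Gamma$ is two-generated.

For $4\leq n<n_0$, the group $\Aut(F_n)$ has property $(T)$ by \cite{KNO,KKN,N1}. The direct product of $\Gamma$ with these finitely many groups has property $(T)$ and maps onto $\Aut(F_n)$ for all $n\geq4$. It is a quotient of a hyperbolic Kazhdan group by \cite{Sh2,BO}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{uniform}]
For $n\geq n_0$, use the images of the two generators of $\Gamma$. Each of the finitely many remaining groups has property $(T)$, and is two-generated by a theorem of B.~H.~Neumann \cite{Ne}. Let $\ep$ be the least of the finitely many resulting constants.
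\end{proof}

\begin{proof}[Proof of Corollary \ref{poly}]
Let $a_1,\dots,a_l$ generate $R$. Let $A$ be the additive group of $R[x_1,\dots,x_n]$, with the following $l+2$ operations: the constant $1$, multiplication by each $a_r$, and the product. The automorphism group acts faithfully on the set $A^n$ of $R$-algebra endomorphisms. This identifies $E_n(A)$ with the subgroup of $Q_n(R)$ generated by the maps which add $1$, $x_j$, $a_rx_j$ or $x_jx_k$ to $x_i$, for distinct $i,j,k$.

We claim that this subgroup contains $x_i\mapsto x_i+f$ whenever $f$ omits $x_i$ and one further variable $x_k$. It suffices to treat products $f$ of the $a_r$ and the variables, and we use induction on their length. If $f=gf'$, where $g$ is some $a_r$ or $x_j$, then our map is, up to inversion, a commutator of $x_i\mapsto x_i+gx_k$ and $x_k\mapsto x_k+f'$. This proves the claim. For $n\geq4$ it covers all monomials of degree at most two. Thus $E_n(A)=Q_n(R)$, and Theorem \ref{general} applies.
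\end{proof}

\begin{proof}[Proof of Corollary \ref{pr}]
Let $O$ be an orbit in $K^n$, and let $Z\subset O$ satisfy $0<|Z|\leq|O|/2$. The function $f=1_Z-|Z|/|O|$ lies in a representation without invariant vectors, and $\|f\|^2\geq|Z|/2$. So one of the two generators $s$ satisfies $|sZ\,\triangle\,Z|=\|sf-f\|^2\geq\ep^2|Z|/2$.
\end{proof}

\end{document}
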